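# Approximating High-Dimensional Earth Mover's Distance within a Constant in Near-Linear Time

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a constant-factor approximation algorithm for the Earth Mover's Distance (EMD) between two sets of $n$ points in $(\mathbb R^d,\ell_p)$, $p\in[1,2]$, that runs in time $\tilde O(nd)$. Previously, a $c$-approximation took time $n^{1+\Theta(1/c)}$ in $\ell_1$ and $n^{1+\Theta(1/c^2)}$ in $\ell_2$, matching the best bounds for approximate closest pair. There are two main ingredients.

- A local algorithm that reduces the cost of any far-from-optimal flow by a constant factor. Its number of probes is polynomial in the size of a ball, even when the improving cycles have many hops.
- A hierarchy of coarse embeddings that supplies warm starts, so that only constantly many improvements are needed on the largest balls.

The algorithm estimates the cost of the optimal matching and does not output a matching.

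## 1 Introduction

For multisets $X=\{x_1,\dots,x_n\}$ and $Y=\{y_1,\dots,y_n\}$ in $(\mathbb R^d,\ell_p)$, the Earth Mover's Distance is
$$\mathrm{EMD}(X,Y)=\min_{\pi:[n]\to[n]\text{ bijection}}\ \sum_{i=1}^n\|x_i-y_{\pi(i)}\|_p .$$
The input has size $O(nd)$, but the underlying graph has $n^2$ edges. In fixed dimension, near-linear time suffices for a constant approximation [I07] and even a $(1+\varepsilon)$-approximation [SA12]. In high dimension, the known near-linear time algorithms lose a factor of roughly $\log n$ in $\ell_1$ [C02, IT03, AIK08, CJLW22] and roughly $\sqrt{\log n}$ in $\ell_2$ [HIS13].

**The Near-Neighbor Approach.** Better approximations come from near-neighbor search. Spanners built by hashing, combined with a min-cost flow solver, give a $c$-approximation in time $n^{1+O(1/c)}$ in $\ell_1$ and $n^{1+O(1/c^2)}$ in $\ell_2$ [HIS13, CKLPPS22]. Recent work extends this approach to ratio $1+\varepsilon$ [AZ23] and to general metrics [APSZ26]. Beretta, Cohen-Addad, Jayaram and Waingarten [BCJW25] bypassed spanners by reducing $(1+\varepsilon)$-approximate EMD to approximate closest pair (CP).

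None of these methods can outrun CP, and no near-linear time constant approximation is known for CP. However, EMD is a single number, and estimating it need not require finding the close pairs. This raises the following question.

> *Can high-dimensional EMD be approximated within a constant in near-linear time, without a faster algorithm for closest pair?*

We show that it can.

**Theorem 1 (Main Theorem).** *For each $p\in[1,2]$ there are a constant $C$ and a randomized algorithm with the following guarantee. Given size-$n$ multisets $X,Y\subset(\mathbb R^d,\ell_p)$, it runs in time $nd\cdot\mathrm{polylog}(nd)$, and with probability at least $2/3$ it outputs a number in $[\mathrm{EMD}(X,Y),\,C\cdot\mathrm{EMD}(X,Y)]$.*

The running time is optimal up to logarithmic factors. To our knowledge, no constant approximation was known even in time $n^{1+o(1)}$. The constant $C$ is very large, and we have not tried to optimize it.

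### 1.1 High-Level Overview and Conceptual Contribution

Most of the flow we analyze is never written down. We access it through an oracle that computes the flow at one point in sublinear time, and we estimate its cost by sampling.

1. **Reducing to small balls.** Rounding the points towards $n^{1-\eta}$ landmarks gives an instance small enough to solve explicitly. What remains is a *truncated* problem: mass may be discarded for a penalty, and a ball whose radius is that penalty contains at most $m=n^\eta$ points.

2. **Local improvement.** Given an oracle for a far-from-optimal flow, we build an oracle for a flow that is cheaper by a constant factor. Each query makes $m^{O(1)}$ calls to the old oracle.

3. **Challenge: improvements multiply.** Starting from a polylogarithmic approximation, we would need about $\log\log n$ improvements. These cost $m^{O(\log\log n)}$, which is too much for constant $\eta$.

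4. **Solution: warm starts from smaller balls.** We use balls of sizes $n^{\eta_i}$, where $\eta_i=\eta/2^{i-1}$. A solution at level $i+1$ and one explicit coarse solution yield a $\mathrm{poly}(1/\eta_i)$-approximation at level $i$. Then $O(\log(1/\eta_i))$ improvements restore the constant. The total exponent is $\sum_i\eta_i\log(1/\eta_i)=O(\eta\log(1/\eta))$.

## 2 Technical Overview

The heart of the proof is step 2. Each point holds a potential determined by its current excess, and flow is pushed along a pair whenever the potential drop exceeds the pair's length by a constant factor. The difficulty is that a useful pair may be hidden among $m$ others. We therefore give each pair a weight, multiply it by $R=(\ln n)^{1/10}$ whenever the pair is used, and sample pairs by weight.

**Why few epochs suffice.** Suppose the flow is expensive but little is being pushed. Then the potentials must drop sharply somewhere along the optimal flow. The drop could be concentrated on a few arcs, and on different ones in each epoch, so it is not enough to track the weights of the optimal arcs.

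Instead, we decompose the difference between the current and optimal flows into cycles and consider their dyadic sub-paths. A Calderón–Zygmund stopping argument shows that the *steep* sub-paths have total length comparable to the cost of the flow.

The endpoints of a sub-path of length $L$ can be joined through a random point of a ball of radius $2L$. The weights along this route need to grow only by the *ratio* of the masses of two balls of radius $\Theta(L)$. These ratios telescope over the scales, so $O(\log m/\log R)$ epochs suffice.

**Why the process is local.** In one epoch, a point needs only $\mathrm{polylog}(n)=R^{O(1)}$ samples of its neighbors. The whole recursion therefore has size $R^{O(\log m/\log R)}=m^{O(1)}$.

## 3 Related Work

**Estimating EMD.** Indyk [I07] estimated planar EMD by decomposing the instance and applying importance sampling, and our last step follows that idea. Implicitly maintained weights, accessed by sampling, are central to [BCJW25]. In general metrics, an additive approximation is possible in subquadratic time [BR24], but it needs nearly quadratic time as the error tends to zero [ABRR25].

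**Local algorithms.** In graphs of maximum degree $\Delta$, a $(1-\varepsilon)$-approximate bipartite matching has local query complexity $\Delta^{\Theta(1/\varepsilon)}$ [BRR23, CR26]. Our algorithm instead exploits a constant-factor slack in the lengths and a bound on ball sizes.

We borrow several ideas. Large multiplicative steps, whose obstructions are charged to additive progress, come from Bar-Yehuda, Censor-Hillel and Schwartzman [BCS17]. Simulating a deep process by progressively filtered samples follows Kapralov, Mitrović, Norouzi-Fard and Tardos [KMNT20]. Telescoping ball-growth ratios are familiar from tree embeddings [FRT04]. Our sketches follow [KOR00, DIIM04].

## 4 Preliminaries

**Notation.** We work on a real RAM with rounding. We write $\mathsf d(x,z)=\|x-z\|_p$ and $B(x,r)$ for the closed ball in the point set under discussion. The notation $\tilde O$ hides factors $\mathrm{polylog}(nd)$.

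We assume that $n$ is large and $\log d\le n$, since otherwise an exact algorithm is fast enough. By Appendix A, distinct points are at distance between $1$ and $\Phi=\mathrm{poly}(nd)$. We merge coincident points and describe the input by an integer demand $b=\mathbf 1_X-\mathbf 1_Y$.

"W.h.p." means with probability $1-n^{-C}$ for a large constant $C$. If such an event fails, we count the run as a failure and set all later quantities to zero inside expectations.

**Truncated EMD.** Add a *ground* vertex $\bot$ to a point set $V$. A flow assigns nonnegative amounts to arcs on $V\cup\{\bot\}$. It *routes* $b$ if outflow minus inflow equals $b(x)$ at each $x\in V$. For a flow $F$ without ground arcs, $\partial F$ is the demand it routes.

Given a penalty $P$, an arc between $x$ and $\bot$ has length $P(x)$, and $\mathrm{EMD}_P(b)$ is the minimum cost of routing $b$. This quantity is subadditive in $b$, is monotone in $P$, and satisfies $\mathrm{EMD}_{aP}\le a\,\mathrm{EMD}_P$ for $a\ge1$. The *leftover* of a flow is the net amount each point sends to $\bot$.

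An *oracle* for a flow returns all arcs at a given point, with their amounts. Random choices are stored on first use, so the answers are consistent.

**Walks.** Let $f$ route $b$. At a point $v$, the *walk along $f$* takes an outgoing arc $e$ with probability $f(e)/(\mathrm{out}(v)+b_-(v))$, and otherwise stops. It also stops on reaching $\bot$. Start mass $b_+(x)$ at each $x$, and mass $f(e)$ along each arc $e$ leaving $\bot$.

By induction on the number of steps, the expected mass traversing any arc $e$ is at most $f(e)$. Hence the walks terminate, and by conservation mass exactly $b_-(v)$ stops at each $v$.

**Sketches.** There is a constant $\alpha=\alpha(p)>0$ such that, for every $s>0$, one can draw a function $h:\mathbb R^d\to\{0,1\}$, computable in time $\tilde O(d)$, with
$$\Pr[h(x)\ne h(z)]\le \mathsf d(x,z)/s,\qquad \Pr[h(x)\ne h(z)]\ge2\alpha\ \text{ if }\ \mathsf d(x,z)\ge s .$$
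For $p=1$, assign pairwise independent random bits to the cells of a randomly shifted grid of side $s$. For $p>1$, do the same after a suitably scaled $p$-stable projection to the line [DIIM04].

A *sketch* $\varphi_s$ concatenates $k=\Theta(\log n)$ independent such bits. Write $\mathrm{Ham}_s(x,z)$ for the Hamming distance between the sketches of $x$ and $z$. By a Chernoff bound, w.h.p. every sketch we draw satisfies, for all pairs,
$$\mathrm{Ham}_s(x,z)<\alpha k\ \Longrightarrow\ \mathsf d(x,z)<s. \tag{1}$$
For each constant $\gamma>0$, there is also an integer constant $C_1$ such that w.h.p.
$$\mathsf d(x,z)\le 2s/C_1\ \Longrightarrow\ \mathrm{Ham}_s(x,z)\le\gamma k, \tag{2}$$
because a given pair violates this with probability at most $2^k(2/C_1)^{\gamma k}$.

**Fact 4.1** ([CKLPPS22]). *On a graph with $E$ edges and integer data bounded by $U$, an integral min-cost flow can be found with high probability in time $E\cdot e^{O((\log E)^{7/8}\log\log E)}\,\mathrm{polylog}\,U$.*

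## 5 A Coarse Embedding

Let $\rho_m(x)$ be the distance from $x$ to its $(m+1)$-st closest point of $V$, counting $x$ itself. Set $\rho_m(x)=\infty$ if $|V|\le m$. This function is $1$-Lipschitz.

**Lemma 5.1.** *Let $|V|\le2n$, $(\log\log n)^{-2}\le\eta\le1/2$, and $m=\lceil n^\eta\rceil$. In time $\tilde O(nd)$ one can draw a set $Z\subseteq V$, a weighted graph $\mathcal H$, a map $\pi$ from $V$ to its nodes, and a scale $\sigma(x)$ for each $x\in V$, equal to $0$ or a power of two. Put $D(x,z)=\mathrm{dist}_{\mathcal H}(\pi x,\pi z)$ and $\rho_Z(x)=\mathsf d(x,Z)$. For some $K=\eta^{-O(1)}$, the following hold.*

- *(a) W.h.p., $\rho_Z(x)\le\min\{\rho_m(x),\sigma(x)\}$ for all $x$. For constant $\eta$, also $\sigma(x)\le C_1\rho_Z(x)$.*
- *(b) W.h.p., $\mathsf d(x,z)=O(D(x,z)+\sigma(x))$ for all $x,z$. If $\sigma(x)\neq\sigma(z)$, then $D(x,z)\ge\sigma(x)+\sigma(z)$.*
- *(c) Given $Z$, we have $\mathbb E\,\sigma(x)\le K\rho_Z(x)$ and $\mathbb E\,D(x,z)\le K\,\mathsf d(x,z)$.*
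- *(d) Given an integer demand of norm $O(n)$, and optionally a uniform penalty, an optimal flow on $V$ under the lengths $D$ can be found in time $\tilde O(n)$.*

*Proof.* Put each point in $Z$ with probability $\Theta(\log n)/m$, and add one arbitrary point. Call the points of $Z$ *landmarks*. W.h.p., $|Z|=\tilde O(n/m)$ and $\rho_Z\le\rho_m$.

Choose $\gamma=\Theta(\eta^2)$ with $\gamma\le\alpha/10$, such that Hamming balls of radius $3\gamma k$ have at most $n^{\eta/2}$ elements. The scales $s$ are the powers of two from $1$ to the first one above $\Phi$. At the top scale we use the constant sketch.

**The graph.** For each $s$, draw a sketch $\varphi_s$. *Layer $s$* consists of the strings within Hamming distance $3\gamma k$ of $\varphi_s(Z)$, and adjacent strings are joined by edges of length $s/k$. Each landmark $a$ is also a node, joined to $\varphi_s(a)$ in layer $s$ by an edge of length $s$.

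We also add the standard hashing spanner on $Z$ [HIS13]. For each $s$, draw $n^{\eta/2}$ fresh sketches, and connect each bucket by a star with true edge lengths, rounded up. Two landmarks at distance at most a small constant times $\eta s$ share a bucket with probability at least $n^{-\eta/4}$. By (1), the spanner w.h.p. has stretch $O(1/\eta)$. In total, $\mathcal H$ has $\tilde O(n^{1-\eta/2})$ edges.

**The map.** For a landmark $a$, set $\sigma(a)=0$ and $\pi a=a$. For any other $x$, let $h_s(x)$ be the Hamming distance from $\varphi_s(x)$ to $\varphi_s(Z)$. Draw independent thresholds $\tau_s$, uniform in $[\gamma k,2\gamma k]$. The point $x$ *stops* at the least scale $s=\sigma(x)$ with $h_s(x)\le\tau_s$, and $\pi x$ is the string $\varphi_s(x)$ in layer $s$. One breadth-first search per layer determines all of this.

**Parts (a) and (b).** Part (a) follows from (1) and (2). Entering or leaving layer $s$ costs $s$, which gives the second claim of (b). In particular, $\sigma(z)\le\sigma(x)+D(x,z)$.

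For the first claim, consider a run of $t$ edges inside layer $s$, and break it every $\lfloor\alpha k/4\rfloor$ edges. Assign to each breakpoint a landmark whose sketch is within $3\gamma k$ of it. By (1), consecutive landmarks are at distance less than $s$. So the run moves the assigned landmark by $O(s+ts/k)$.

On a path from $\pi x$ to $\pi z$, each run either lies in layer $\sigma(x)$ and comes first, or follows an edge of length $s$. The points $x$ and $z$ are within $\sigma(x)$ and $\sigma(z)$ of their own landmarks. Summing gives (b).

**Part (c).** By Markov's inequality, $x$ fails to stop at scale $s$ with probability at most $\rho_Z(x)/(\gamma s)$, independently across scales. So, given that $x$ reaches scale $s$, its expected stopping scale is $O(s+\rho_Z(x)/\gamma)$. This bounds $\mathbb E\sigma(x)$.

Let $\delta=\mathsf d(x,z)$ and $\rho=\min\{\rho_Z(x),\rho_Z(z)\}$. Going through the spanner gives
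$$D(x,z)=O\big((\sigma(x)+\sigma(z)+\delta)/\eta\big). \tag{3}$$
This suffices if $\delta\ge\rho$. Otherwise, neither point stops at a scale $s\le\rho$, and the expected number of scales $s>\rho$ reached by both is $O(\log(1/\gamma))$.

Fix such a scale. Since $|h_s(x)-h_s(z)|\le\mathrm{Ham}_s(x,z)$, the probability that exactly one point stops, or that $\mathrm{Ham}_s(x,z)>\gamma k$, is at most $2\delta/(\gamma s)$. In that event, (3) has expectation $O(s/(\gamma\eta))$. In the remaining event, if both points stop, a shortest path between their sketches stays in the layer. Its length is $\mathrm{Ham}_s(x,z)\,s/k$, which has expectation at most $\delta$. Summing over scales proves (c).

**Part (d).** Apply Fact 4.1 to $\mathcal H$. The resulting flow is acyclic. Move the $O(n)$ units of demand along it in topological order, storing them in balanced trees that support splitting and concatenation. This recovers which point is sent to which. ∎

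## 6 Improving a Flow Locally

Throughout the rest of the paper, $R=\lceil(\ln n)^{1/10}\rceil$. In this section, $m\le n$ satisfies $\ln m\ge R^9$. The penalty $P:V\to[1/2,R]$ is $\frac1{10}$-Lipschitz, and
$$|B(x,5P(x))|\le m\quad\text{whenever }P(x)>1/2. \tag{4}$$
An arc between two points has length $\ell(x,z)=\mathsf d(x,z)+1$, and a ground arc at $x$ has length $P(x)$.

A pair is *admissible* if $\ell(x,z)<P(x)+P(z)$. This forces $P(x)>1/2$ and $\mathsf d(x,z)\le3P(x)$, so each point lies in at most $m$ admissible pairs. A flow is admissible if all its arcs between points are. Its arcs then have lengths in $[1/2,2R]$. Let $\Lambda$ be the minimum cost of routing the real-valued demand $b$.

**Lemma 6.1 (Local improvement).** *Given an oracle for an admissible flow $F$ routing $b$, there is an oracle for an admissible flow $F'$ routing $b$ such that, w.h.p.,*
$$\mathrm{cost}(F')\le\tfrac{29}{30}\,\mathrm{cost}(F)+8\Lambda .$$
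*W.h.p., every query takes $m^{O(1)}$ time and $m^{O(1)}$ calls to the oracle for $F$, to $P$, and to a procedure listing the balls in (4).*

### 6.1 The Algorithm

Let $c=\mathrm{cost}(F)$. Let $\mu(x)$ be the total amount of $F$ on the arcs at $x$, so that $\mu(x)\ge|b(x)|$ and $\sum_x\mu(x)\le4c$. Discard the points with $\mu(x)=0$. We use two kinds of *links*.

- Each arc $e$ of $F$, including ground arcs, is an *old link* of fixed weight $F(e)$.
- Pairs of points are *new links*. For each $x$, each power of two $S$ with $1\le S\le P(x)-1$, and each $v\in B(x,S)\setminus\{x\}$, add $\mu(x)\mu(v)/\mu(B(x,S))$ to the initial weight of $\{x,v\}$.

All new links of positive weight are admissible. Let $\nu(x)$ be the total initial weight of all links at $x$. Then $\nu\ge\mu$ and $\sum_x\nu(x)=O(c\log R)$.

Pushing along a link, in either direction, has *price* $\ell$ per unit. There is one exception: the first $R^4$ pushes against the direction of an old link have price $-\ell$, since together they cancel its flow. After them, the link is *exhausted*. The *excess* $\xi(x)$ is the net amount pushed into $x$ so far.

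> **Algorithm Improve.** Repeat for $T=\lceil C_2\ln m/\ln R\rceil$ epochs, where $C_2$ is a large constant.
>
> 1. Each point $x$ holds an estimate $\tilde\xi(x)$ of its excess. Let $y(x)$ be $R^3\tilde\xi(x)/\nu(x)$ clipped to $[-P(x),P(x)]$, and let $y(\bot)=0$.
> 2. On each link, push $R^{-4}$ times its weight from $u$ to $v$ if $y(u)-y(v)\ge\text{price}+\ell/2$. Call such a link *hot*.
> 3. Multiply the weight of each hot new link by $R$.
> 4. Each point estimates the total weight of its new links. If the estimate exceeds $\frac32\nu(x)$, the point *resets*, dividing all these weights by $R$.
>
> Output $F'$: add all pushes to $F$, cancel opposite flows, and send the true excesses to $\bot$.

Section 6.4 ensures that $\tilde\xi(x)$ has error at most $\nu(x)/(50R^3)$, and that the estimate in step 4 has error at most $\nu(x)/2$. We assume this for now. By induction, the new links at $x$ weigh at most $2\nu(x)$ at the start of every epoch.

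Let $\Gamma$ be the sum, over all pushes, of amount times length.

### 6.2 Pushing Reduces the Cost

**Claim 6.2.** $\mathrm{cost}(F')\le c-\Gamma/4+O(c\log R/R)$.

*Proof.* Let $\psi_x(0)=0$, and let $\psi_x'(z)$ be $R^3z$ clipped to $[-P(x),P(x)]$. Consider
$$\Psi=\sum_{\text{pushes}}\text{amount}\cdot\text{price}+\sum_x\nu(x)\,\psi_x\big(\xi(x)/\nu(x)\big).$$
The derivative of the second sum with respect to $\xi(x)$ is within $1/50$ of $y(x)$. So, to first order, each unit pushed lowers $\Psi$ by at least $\ell/2-2/50$.

The amount $A(x)$ pushed at $x$ in one epoch is at most $3R^{-4}\nu(x)$. The second-order term is at most $\sum_xR^3A(x)^2/(2\nu(x))$, which is at most $3/R$ per unit pushed. Since $\ell\ge1/2$, each unit lowers $\Psi$ by at least $\ell/4$. Thus $\Psi\le-\Gamma/4$ at the end.

Finally, $P(x)|z|\le\psi_x(z)+P(x)^2/(2R^3)$. Hence $\mathrm{cost}(F')\le c+\Psi+\sum_x\nu(x)/(2R)$. ∎

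We record two consequences of the push rule. Let $\mathrm{hot}(x)$ be the weight of the hot links at $x$, summed over all epochs, and let $\mathrm{res}(x)$ be the number of resets at $x$. Then
$$\sum_x\mathrm{hot}(x)=O(R^4\Gamma),\qquad \sum_x\nu(x)\,\mathrm{res}(x)=O(c\log R+R^5\Gamma). \tag{5}$$
The first bound is immediate. For the second, a point that resets has new links of weight more than $\nu(x)$, and these lose at least half their weight. The total weight ever created is the initial weight plus $O(R^5\Gamma)$.

### 6.3 An Expensive Flow Causes Many Pushes

Let $F^*$ be an optimal flow. We may take it admissible, with total amount $|b(x)|$ at each $x$. Together, $F^*$ and the reverse of $F$ form a circulation. Decompose it into simple cycles with amounts. The cycles through $x$ have total amount at most $2\mu(x)$. The sum of amount times length over all cycles is $c+\Lambda\le2c$.

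**Dyadic sub-paths.** Lay out each cycle as a half-open interval, with each arc occupying its length. Bisect this interval recursively, and discard the intervals that contain no midpoint of an arc.

Stop at an interval $I$ if it contains the midpoint of an arc of length at least $2|I|$. Such a *leaf* lies inside that arc, whose length is less than $4|I|$ because the parent was not a leaf.

For each interval $I$ in the resulting tree, define:

- $Q_I$, the sub-path formed by the arcs with midpoints in $I$, which has length at most $4|I|$;
- $\lambda_I$, the amount of its cycle;
- $L_I$, the power of two in $[4|I|,8|I|)$.

Call $I$ *steep* in an epoch if the values of $y$ at the two ends of $Q_I$ differ by at least $16L_I$. Roots are never steep, since their ends coincide. Nor is $I$ steep if $Q_I$ contains $\bot$, because $|y(x)|\le P(x)$ is at most the length of any path from $x$ to $\bot$.

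Let $S_t=\sum_{I\text{ steep in epoch }t}\lambda_I|I|$. Let $A_t$ be the total weight of the old links that are hot in epoch $t$.

**Claim 6.3.** *In every epoch $t$,*
$$c/2-2\Gamma-3RA_t\ \le\ \langle y,b\rangle\ \le\ 64\Lambda+270S_t+2RA_t .$$

*Proof.* For an arc $e$, let $\nabla_e$ be $y(\text{tail})-y(\text{head})$. Then $|\nabla_e|\le2R$, and
$$\langle y,b\rangle=\sum_eF(e)\nabla_e=\sum_eF^*(e)\nabla_e .$$
An old link that is not hot has $|\nabla_e|<3\ell_e/2$. If it is also not exhausted, then $\nabla_e>\ell_e/2$. The exhausted links have total cost at most $\Gamma$. This gives the lower bound.

For the upper bound, let $\mathcal M$ be the family of maximal intervals that have a steep child. They are disjoint. None is steep, by maximality and because roots are not steep.

For $I\in\mathcal M$, the sum of $\nabla_e$ over the $F^*$-arcs of $Q_I$ equals the drop of $y$ along $Q_I$ plus the sum of $\nabla_e$ over its $F$-arcs. This is at most $16L_I+\frac32\cdot4|I|\le134|I|$, plus $2R$ for each hot old link in $Q_I$. Since $|I|$ is twice the length of a steep child, these intervals contribute at most $270S_t+2RA_t$.

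Every other $F^*$-arc has a leaf $I$ that is not steep. So it satisfies $\nabla_e\le16L_I\le128|I|\le64\ell_e$. ∎

**Claim 6.4.** $\sum_tS_t=O(c\ln m/\ln R)+O(R^7)(c+\Gamma)$.

*Proof.* Consider only intervals that are steep at least once. Fix such an $I$, let $x,z$ be the ends of $Q_I$, and let $L=L_I$. Then $1\le L\le R$. Since $P(x)+P(z)\ge16L$ and $P$ is $\frac1{10}$-Lipschitz, every point of $Q_I$ has penalty at least $7L$.

**Counting the steep epochs of $I$.** For $v\in B(x,2L)$, put
$$p_I(v)=\frac{\mu(v)}{\mu(B(x,2L))},\qquad g_I=\ln\frac{\mu(B(z,4L))}{\mu(B(x,2L))}\ge0 .$$
We have $\ell(x,v)\le3L$ and $\ell(z,v)\le4L$. So whenever $I$ is steep, one of the new links $\{x,v\}$ and $\{z,v\}$ is hot.

For $u\in\{x,z\}$ with $u\ne v$, the initial weight of $\{u,v\}$ is at least $e^{-g_I}\mu(u)p_I(v)$. It is multiplied by $R$ in each hot epoch, and divided by $R$ at each reset of $u$ or $v$. Hence this link is hot with weight below $\mu(u)p_I(v)$ in at most
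$$1+g_I/\ln R+\mathrm{res}(u)+\mathrm{res}(v)$$
epochs. In each of its other hot epochs, $p_I(v)$ is at most its weight divided by $\mu(u)$. Averaging over $v\sim p_I$, the number of steep epochs of $I$ is at most
$$2+\frac{2g_I}{\ln R}+2\sum_vp_I(v)\,\mathrm{res}(v)+\sum_{u\in\{x,z\}}\Big(\mathrm{res}(u)+\frac{\mathrm{hot}(u)}{\mu(u)}\Big). \tag{6}$$
We multiply (6) by $\lambda_I|I|$ and sum over $I$.

**The terms without $g_I$.** There are $O(\log R)$ values of $L$. For each value, $\sum\lambda_I|I|\le2c$, and the intervals starting (or ending) at a given point $u$ have total amount at most $2\mu(u)$.

By the definition of the initial weights, it follows that $\sum_I\lambda_Ip_I(v)=O(\nu(v)\log R)$ for every $v$. Using $|I|\le R$ and (5), these terms total $O(R^7)(c+\Gamma)$.

**The terms with $g_I$.** For a point $a$ with $P(a)\ge7$, let $E(a)=\ln\big(\mu(B(a,3P(a)))/\mu(a)\big)$. Set $E=0$ at all other vertices. Every point $a$ on $Q_I$ satisfies $8L\le3P(a)$ and
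$$g_I\le\ln\frac{\mu(B(a,8L))}{\mu(B(a,L))}.$$

Fix a position on a cycle, lying in an arc $e$. For each interval $I$ containing this position, $e$ either belongs to $Q_I$ or is adjacent to it. So an endpoint of $e$ lies on $Q_I$. These intervals have distinct values of $L$, so the ratios telescope, and their $g_I$ sum to at most $3E(\mathrm{tail}\,e)+3E(\mathrm{head}\,e)$. Integrating over positions,
$$\sum_I\lambda_I|I|g_I\le3\sum_e\big(F(e)+F^*(e)\big)\,\ell_e\,\big(E(\mathrm{tail}\,e)+E(\mathrm{head}\,e)\big). \tag{7}$$

If $u\in B(a,3P(a))$ and $P(a)\ge7$, then $P(u)>1/2$ and $a\in B(u,5P(u))$. By (4), each $u$ lies in at most $m$ such balls. Therefore $\sum_a\mu(a)e^{E(a)}=O(mc)$.

Now substitute $E\le\ln(mR)+e^E/(mR)$ into (7). The first part contributes $O(c\ln m)$. The second contributes $O(c)$, because $\ell_e\le2R$ and the arcs at $a$ have total amount at most $2\mu(a)$. ∎

Sum Claim 6.3 over the epochs. We have $\sum_tA_t\le2R^4\Gamma$ and $T\ge R^8$. For large enough $C_2$, Claim 6.4 gives
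$$T\,(c/2-2\Gamma-64\Lambda)\le\tfrac{T}{10}(c+\Gamma).$$
Hence $\Gamma\ge c/6-31\Lambda$, and Claim 6.2 gives the cost bound in Lemma 6.1.

### 6.4 Implementing the Algorithm Locally

The *record* of $x$ for epoch $t$ consists of $y(x)$ and a bit saying whether $x$ reset in epoch $t-1$. The weight $w_t(e)$ of a link, and its push in epoch $t$, are determined by its initial weight and its endpoints' records up to $t$.

To produce its next record, $x$ estimates two sums over its links: the change in its excess, and its new-link weight after step 3. Both have the form $\sum_ew_t(e)a_e$ with $|a_e|\le R$, where $\sum_ew_t(e)\le3\nu(x)$.

Draw fresh uniform values $\theta_e\in[0,1]$, and sample $e$ if $\theta_e\le Nw_t(e)/\nu(x)$. Divide each sampled term by its sampling probability. By Bernstein's inequality, the error is w.h.p. $O(R\,\nu(x)\sqrt{\log n/N})$. A suitable $N=R^{O(1)}$ makes this at most $\nu(x)/(50R^3T)$. Summed over the epochs, this gives the accuracy assumed above.

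To find the sample without examining every neighbor's history, filter it in stages $i=1,\dots,t$. Stage $i$ keeps the links with
$$\theta_e\le N R^{\,t-i}\,w_i(e)/\nu(x).$$
Weights grow by a factor of at most $R$ per epoch, so these sets are nested, and the last one is the sample. W.h.p., stage $i$ keeps at most $6NR^{t-i}$ links. Only for these links do we request the neighbor's records up to epoch $\min\{i+1,t\}$.

Let $Q(t)$ bound the number of record computations needed to obtain a point's records up to $t$. Then $Q(1)=1$ and
$$Q(t+1)\le1+(6N+1)Q(t)+\sum_{i<t}6NR^{t-i}Q(i+1).$$
By induction, $Q(T)\le(20NR)^T=m^{O(1)}$.

Each record computation also needs the initial weights at its point, which take $m^{O(1)}$ calls. To answer a query to $F'$ at $x$, compute the records of $x$ and of its at most $m$ neighbors. These determine every push at $x$ and its true excess. This completes the proof of Lemma 6.1. ∎

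## 7 Warm Starts from Smaller Balls

Fix a small constant $\eta>0$. In this section, $V$ carries an integer demand $b^\circ$ of norm $O(n)$. We are given a radius $\Delta$ such that every ball of radius $10\Delta$ has at most $\lceil n^\eta\rceil$ points and can be listed in time $\tilde O(dn^\eta)$. Let $\tau=\mathrm{EMD}_\Delta(b^\circ)$.

The next lemma raises the penalty by a factor $R$ and loses only a constant.

**Lemma 7.1.** *Let $F$ be a flow without ground arcs, with an oracle of query time $Q$. Let $b=b^\circ-\partial F$, let $r\le\Delta/R$, and put*
$$U=\tau+\mathrm{cost}(F)+r\|b\|_1 .$$
*After $\tilde O(nd)$ preprocessing, one obtains an oracle for a flow $f$ routing $b$. Its expected cost is $O(U)$ when arcs between points have length $\mathsf d+r$ and ground arcs have length $Rr$. Its query time is $n^{O(\eta\log(1/\eta))}\cdot\tilde O(Q+d)$. The implied constants in the cost and the exponent do not depend on $\eta$.*

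*Proof.* Rescale so that $r=1$. For $i=1,\dots,J$, where $J=1+\lceil\log_2\log_2R\rceil$, let $\eta_i=\eta/2^{i-1}$ and $m_i=\lceil n^{\eta_i}\rceil$. Let $P_i(x)$ be $\rho_{m_i}(x)/10$ clipped to $[1/2,R]$.

Then $R=P_1\ge P_2\ge\dots\ge P_J$. Each pair $(m_i,P_i)$ meets the hypotheses of Section 6, and $P_i(x)$ can be computed by listing one ball. The optimum at every level is at most $\mathrm{EMD}_\Delta(b)+\|b\|_1\le U$. So $s$ applications of Lemma 6.1 turn a flow of cost $c$ into one of cost at most
$$(29/30)^s\,c+240\,U. \tag{8}$$

We build flows $f_J,\dots,f_1$, where $f_i$ is admissible for $P_i$ and has cost $c_i$ under that penalty. For $f_J$, send all demand to $\bot$, at cost at most $RU$, and improve $O(\log R)$ times. Then $c_J\le241U$.

**The warm start.** Suppose $f_{i+1}$ is built. Let $f'$ be its arcs between points, and let $b'$ be its leftover. Apply Lemma 5.1 with parameter $\eta_{i+1}$ and fresh randomness, obtaining $D$, $\sigma$ and $K=\eta_i^{-O(1)}$. Let $G$ be a $D$-optimal flow for $b^\circ$ with penalty $\Delta$.

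The flow $H$ consisting of $G$ and the reverses of $F$ and $f'$ routes $b'$. By Lemma 5.1(c), its expected cost under $D$ is at most $K(U+c_{i+1})$.

Let $N(x)$ consist of $x$ and the points $v$ with $\mathsf d(x,v)+1\le P_i(x)$. Consider the walks along $H$. If a walk starts at $x$, stays in $N(x)$, and stops at a point $z$, send its mass along the admissible arc $(x,z)$. Serve the ends of every other walk by ground arcs. Together with $f'$, this is an admissible flow $\hat f_i$ routing $b$.

A walk that begins or ends at $\bot$ has $D$-length at least $\Delta\ge R$, which pays for its ground arc. Consider any other walk, from $x$ to $z$, of $D$-length $\lambda$. By Lemma 5.1(b), it stays within distance $O(\lambda+\sigma(x))$ of $x$.

- If it stays in $N(x)$, its replacement costs $\mathsf d(x,z)+1$.
- If it leaves $N(x)$ at a point $v$, then $P_i(x)<\mathsf d(x,v)+1$. Its replacement costs $P_i(x)+P_i(z)\le2P_i(x)+\mathsf d(x,z)$.

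In both cases the cost per unit is $O(\lambda+\sigma(x)+1)$, and it is also at most $2R$. By Lemma 5.1(a) and (c),
$$\mathbb E\min\{\sigma(x),R\}+1=O(KP_{i+1}(x)).$$
Since $\sum_xP_{i+1}(x)|b'(x)|\le c_{i+1}$, we obtain
$$\mathbb E\,\mathrm{cost}(\hat f_i)=O\big(K(U+c_{i+1})\big).$$

Improve $\hat f_i$ a total of $s_i=O(\log(1/\eta_i))$ times to obtain $f_i$. By (8), we can ensure
$$\mathbb E c_i\le240U+(U+\mathbb Ec_{i+1})/2 .$$
By induction, $\mathbb Ec_i\le481U$ for all $i$. Take $f=f_1$.

**Query time.** The probabilities that a walk from $x$ stays in $N(x)$ and stops at each given point solve a linear system with at most $m_i$ unknowns. Setting it up takes $O(m_i)$ calls to the oracles for $F$ and $f_{i+1}$, and lookups in $G$. A query to $\hat f_i$ at $z$ needs this only for $z$ and its admissible neighbors.

So a query to $f_i$ makes $m_i^{O(s_i)}$ calls to the previous level, to $F$, and to the ball-listing procedure. Multiplying over the levels gives $n^a$, where
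$$a=O\Big(\eta_J\log R+\sum_i\eta_i\log(1/\eta_i)\Big)=O(\eta\log(1/\eta)).\qquad∎$$

## 8 Proof of the Main Theorem

Let $\mathrm{OPT}=\mathrm{EMD}(b)$ for the input demand $b$. We fix the constant $\eta$ at the end, and from now on constants may depend on it. Each use of Markov's inequality below fails with probability at most $1/100$.

**Step 1: Reducing to small balls.** Apply Lemma 5.1 to the input, and compute the optimal cost $W$ of routing $b$ under $D$. Let $V_s=\{x:\sigma(x)=s\}$, and let $b_s$ be the restriction of $b$ to $V_s$.

**Claim 8.1.** *With probability at least $0.97$, $W+\sum_s\mathrm{EMD}_s(b_s)=\Theta(\mathrm{OPT})$.*

*Proof.* For the upper bound, take an optimal matching. By Lemma 5.1(c), its expected cost under $D$ is at most $K\cdot\mathrm{OPT}$. Replace each pair whose points have different scales by two ground arcs. By Lemma 5.1(b), these cost at most $D(x,z)$. Apply Markov's inequality.

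For the lower bound, fix $Z$. Let $F$ be the arcs between points of an optimal flow for $M=\mathrm{EMD}_{\rho_Z}(b)$, and let $b'$ be that flow's leftover. Under $D$, the demand $b'$ can be routed at cost at most $W+\mathrm{cost}_D(F)$. By Lemma 5.1(b),
$$\mathrm{OPT}\le\mathrm{cost}(F)+\mathrm{EMD}(b')\le M+O\Big(W+\mathrm{cost}_D(F)+\sum_x\sigma(x)|b'(x)|\Big).$$
The flow $F$ does not depend on the sketches or thresholds, so the last two terms have expectation $O(M)$. Finally, $M\le\sum_s\mathrm{EMD}_s(b_s)$ because $\rho_Z\le\sigma$. ∎

For each $s>0$, put $\Delta_s=s/(20C_1^2)$ and $\tau_s=\mathrm{EMD}_{\Delta_s}(b_s)$. This is within a constant factor of $\mathrm{EMD}_s(b_s)$.

Store $V_s$ in a table keyed by a fresh sketch at scale $s'=s/(2C_1)$. To list $B(x,10\Delta_s)$, inspect all keys within Hamming distance $\gamma k$ of the sketch of $x$, and compute true distances.

By (2), this finds the whole ball. By (1) and Lemma 5.1(a), every point inspected is within $s'<\rho_m(x)$ of $x$, so there are at most $m=\lceil n^\eta\rceil$ of them. Thus each $V_s$ meets the hypotheses of Section 7.

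**Step 2: An oracle for each class.** Fix $s$, and write $\Delta=\Delta_s$. Negating $b_s$ if necessary, assume that its entries have a nonnegative sum. Put $r_0=\Delta/R^{11}\le\Delta/k$.

Partition $V_s$ into *cells* according to a fresh sketch at scale $\Delta$. By (1), each cell has at most $m$ points. In each cell $A$, take an optimal flow with penalty $r_0$, and let $t_A$ be its cost. It can be computed on demand in time $d\cdot m^{O(1)}$.

A pair is separated with probability at most $k\,\mathsf d(x,z)/\Delta$, and then costs at most $2r_0$. Hence $\mathbb E\sum_At_A\le3\tau_s$. Let $F_0$ be the union of the arcs between points in these flows, and let $b_0$ be the leftover.

Apply Lemma 7.1 eleven times, with $r=r_0,Rr_0,\dots,R^{10}r_0$. Start from $F=F_0$, and after each application add the new arcs between points to $F$. Each application increases $U$ by at most the cost of the new flow, so $\mathbb EU=O(\tau_s)$ throughout.

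Let $f$ consist of the arcs between points from the eleven flows, with their increased lengths, together with the ground arcs of the last flow. Then $f$ routes $b_0$ with penalty $\Delta$, all its arcs have length at least $r_0$, and $\mathbb E\,\mathrm{cost}(f)=O(\tau_s)$. Its query time is $\tilde O(d)\cdot n^{O(\eta\log(1/\eta))}$. Choose $\eta$ so that this is $\tilde O(d\sqrt n)$.

Let $\lambda_x$ be the length of the walk along $f$ from $x$, capped at $\Delta$. Sampling it takes at most $R^{11}$ queries. Define
$$\mathrm{val}_s=\sum_At_A+2\sum_x(b_0)_+(x)\,\mathbb E\lambda_x ,$$
where the expectation is over the walk. Then $\mathrm{val}_s\le\sum_At_A+2\,\mathrm{cost}(f)$.

Conversely, $\mathrm{val}_s\ge\tau_s$. Indeed, the walks that stop before reaching length $\Delta$ form a partial transport for $b_0$. The remaining supply has $\lambda_x=\Delta$, and the remaining demand is no larger than the remaining supply. Send both to $\bot$.

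By Markov's inequality and Claim 8.1,
$$W+\sum_s\mathrm{val}_s=\Theta(\mathrm{OPT}). \tag{9}$$

**Step 3: Sampling.** We first compute a crude bound $q_A\ge t_A$ for every cell, as in the quadtree algorithm. Draw fresh sketches at the scales $u=r_0,r_0/2,\dots$, ending with the first that is at most $1$. A *$u$-group* is a maximal set of points of $A$ that agree on all these sketches of scale at least $u$. Set
$$q_A=\sum_u2u\sum_{u\text{-groups }g}|b_s(g)| .$$

By (1), a $u$-group has diameter less than $u$, and the last groups are single points. Move the imbalance of each group to a representative of its parent group, and that of each top group to $\bot$. This shows $t_A\le q_A$.

A pair lies in different $u$-groups with probability at most $2k\,\mathsf d(x,z)/u$. Comparing with the optimal flow in $A$ gives $\mathbb Eq_A=\tilde O(t_A)$. By Markov's inequality, the total $q=\sum_Aq_A$ over all classes is $\tilde O(\mathrm{OPT})$. If $q=0$, then every $\mathrm{val}_s$ is zero.

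Otherwise, sample a cell $A$ with probability $q_A/q$ and solve it. Let $\beta_A=\sum_{x\in A}(b_0)_+(x)$. If $\beta_A>0$, sample $x\in A$ in proportion to $(b_0)_+(x)$ and run one walk from it. The quantity
$$q\cdot\frac{t_A+2\beta_A\lambda_x}{q_A}$$
has mean $\sum_s\mathrm{val}_s$. It lies in $[0,(1+2R^{11})q]$, because $r_0\beta_A\le t_A\le q_A$.

By Hoeffding's inequality, the average of $\mathrm{polylog}(nd)$ samples is w.h.p. within any desired constant fraction of $\mathrm{OPT}$ of its mean. Add $W$ and multiply by a suitable constant. By (9), the result lies in $[\mathrm{OPT},C\cdot\mathrm{OPT}]$ with probability at least $0.9$.

Preprocessing takes time $\tilde O(nd)$, and all the samples together take time $\tilde O(d\sqrt n)$. We abort if these bounds are exceeded. This proves Theorem 1. ∎

## A Reduction to Polynomial Aspect Ratio

By [BCJW25, Lemma A.1], in time $\tilde O(nd)$ one can compute $\beta$ such that $\mathrm{OPT}\le\beta\le\mathrm{poly}(nd)\cdot\mathrm{OPT}$ with probability $1-o(1)$. The lemma is stated for $\ell_1$, which is within a factor $d$ of $\ell_p$. If $\beta=0$, output $0$.

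In each coordinate, sort the points and shrink every gap larger than $\beta$ to exactly $\beta$. The pairs of an optimal matching are unaffected, and every affected pair remains at distance at least $\beta$. So $\mathrm{OPT}$ is unchanged, and the diameter is now at most $2nd\beta$.

Finally, round all coordinates to multiples of a sufficiently small $\beta/\mathrm{poly}(nd)$. This changes $\mathrm{OPT}$ by at most $\mathrm{OPT}/10$. Rescaling gives the range of distances assumed in Section 4.

## References

- [ABRR25] A. Azarmehr, S. Behnezhad, M. Roghani, A. Rubinstein. Tight pair query lower bounds for matching and earth mover's distance. arXiv:2510.16351.
- [AIK08] A. Andoni, P. Indyk, R. Krauthgamer. Earth mover distance over high-dimensional spaces. SODA 2008.
- [APSZ26] A. Andoni, M. Paez, K. Singal, T. Zhang. Fast geometric spanners via approximate nearest neighbor search. arXiv:2609.26934.
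- [AZ23] A. Andoni, H. Zhang. Sub-quadratic $(1+\varepsilon)$-approximate Euclidean spanners, with applications. FOCS 2023.
- [BCJW25] L. Beretta, V. Cohen-Addad, R. Jayaram, E. Waingarten. Approximating high-dimensional earth mover's distance as fast as closest pair. arXiv:2508.06774.
- [BCS17] R. Bar-Yehuda, K. Censor-Hillel, G. Schwartzman. A distributed $(2+\varepsilon)$-approximation for vertex cover in $O(\log\Delta/\varepsilon\log\log\Delta)$ rounds. JACM 2017.
- [BR24] L. Beretta, A. Rubinstein. Approximate earth mover's distance in truly-subquadratic time. STOC 2024.
- [BRR23] S. Behnezhad, M. Roghani, A. Rubinstein. Local computation algorithms for maximum matching: new lower bounds. FOCS 2023.
- [C02] M. Charikar. Similarity estimation techniques from rounding algorithms. STOC 2002.
- [CJLW22] X. Chen, R. Jayaram, A. Levi, E. Waingarten. New streaming algorithms for high dimensional EMD and MST. STOC 2022.
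- [CKLPPS22] L. Chen, R. Kyng, Y. Liu, R. Peng, M. Probst Gutenberg, S. Sachdeva. Maximum flow and minimum-cost flow in almost-linear time. FOCS 2022.
- [CR26] E. Cohen, M. Roghani. Optimal LCA and sublinear estimation for bipartite matching in $\Delta^{O(1/\varepsilon)}$ queries. arXiv:2611.06024.
- [DIIM04] M. Datar, N. Immorlica, P. Indyk, V. Mirrokni. Locality-sensitive hashing scheme based on $p$-stable distributions. SoCG 2004.
- [FRT04] J. Fakcharoenphol, S. Rao, K. Talwar. A tight bound on approximating arbitrary metrics by tree metrics. JCSS 2004.
- [HIS13] S. Har-Peled, P. Indyk, A. Sidiropoulos. Euclidean spanners in high dimensions. SODA 2013.
- [I07] P. Indyk. A near linear time constant factor approximation for Euclidean bichromatic matching (cost). SODA 2007.
- [IT03] P. Indyk, N. Thaper. Fast image retrieval via embeddings. Workshop on Statistical and Computational Theories of Vision, 2003.
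- [KMNT20] M. Kapralov, S. Mitrović, A. Norouzi-Fard, J. Tardos. Space efficient approximation to maximum matching size from uniform edge samples. SODA 2020.
- [KOR00] E. Kushilevitz, R. Ostrovsky, Y. Rabani. Efficient search for approximate nearest neighbor in high dimensional spaces. SICOMP 2000.
- [SA12] R. Sharathkumar, P. Agarwal. A near-linear time $\varepsilon$-approximation algorithm for geometric bipartite matching. STOC 2012.
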